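# Optimal low-rank quantum state tomography with Pauli measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of an $n$-qubit state of rank at most $r$ when each qubit of each copy is measured in a Pauli basis. Let $d=2^n$. For $r\le d^{\Omega(1)}$ we show that $O(dr^2)$ copies suffice for any fixed accuracy. This matches the lower bound for arbitrary adaptive single-copy measurements, whereas the previous Pauli bound was $O(3^nr^2n)$. We also determine the dependence on accuracy. For $r\ge3$, in a polynomial range of parameters, nonadaptive Pauli tomography to trace distance $\varepsilon$ takes $\Theta(dr^2/\varepsilon^4)$ copies. For every rank we prove the bound $O(dr^{\log_25}/\varepsilon^4)$, and for pure states the optimal bound $O(d/\varepsilon^2)$.

## 1. Introduction

Carpentier and Kim [1] analysed iterative hard thresholding for low-rank trace regression. Their main application was multiple-ion tomography. In that experiment, each qubit of a copy of an unknown state $\rho$ is measured in one of the three Pauli bases, and all $n$ outcomes are recorded. We call this a *Pauli measurement*. The basic statistical question is how many copies are needed when $\rho$ has rank at most $r$.

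We use the infidelity $1-F$, where $F=\|\sqrt\rho\sqrt{\hat\rho}\|_1^2$, and the trace distance $\frac12\|\rho-\hat\rho\|_1\le\sqrt{1-F}$. A scheme is *nonadaptive* if all its measurements are chosen in advance.

### Previous results

The following bounds are for trace distance $\varepsilon$.

- With arbitrary measurements on single copies, the complexity is $\Theta(dr^2/\varepsilon^2)$ [2, 3]. Nayak and Zhou [4] proved the lower bound for adaptive schemes. The known optimal schemes use entangled bases.
- With Pauli measurements, Guţă, Kahn, Kueng and Tropp [5] obtained $O(3^nr^2n/\varepsilon^2)$.
- Yu [6] obtained $O(10^n/\varepsilon^2)$ with no rank assumption. His Frobenius bound, followed by rank truncation, gives $O(5^nr/\varepsilon^2)$.
- Acharya, Dharmavarapu, Liu and Yu proved the lower bound $\Omega(10^n/(\sqrt n\,\varepsilon^2))$ for $r=d$ [8]. They raised the low-rank problem in [7].
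- For $r=1$, Grewal, Gupta, He, Sen and Singhal [9] obtained $O(d/\varepsilon^2)$ up to polylogarithmic factors.

To my knowledge, no bound with exponential growth below $3^n$ was known even for $r=2$.

### New results

Throughout, $C$ denotes absolute constants, $c=10^{-5}$, and $0<\gamma\le1$. The upper bounds hold for every state of rank at most $r$, with no condition on its spectrum or eigenvectors.

**Theorem 1.** If $r/\gamma\le d^c$, there is a nonadaptive Pauli scheme that uses $Cdr^2/\gamma^2$ copies and has $\mathbb E(1-F)\le C\gamma$. With independent uniformly random Pauli bases, $Cd(r^2/\gamma^2+n)$ copies suffice.

**Theorem 2.** For all $1\le r\le d$ and all $\gamma$, there is a nonadaptive Pauli scheme that uses $Cdr^{\log_25}/\gamma^2$ copies and has $\mathbb E(1-F)\le\gamma$. For $r=1$, $Cd/\gamma$ copies suffice.

**Theorem 3.** Let $r\ge3$ and $(r/d)^{1/30}\le\varepsilon\le1/6000$. Consider a nonadaptive scheme that uses products of single-qubit POVMs. If it achieves trace distance $\varepsilon$ with probability $2/3$ on all states of rank at most $r$, then it uses $\Omega(dr^2/\varepsilon^4)$ copies. If $r\ge Cn$, the same holds for adaptive Pauli schemes.

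These theorems have four consequences.

1. At any fixed small accuracy and for $r\le d^{c/2}$, nonadaptive Pauli measurements are optimal among **all** single-copy measurements, up to a constant factor.
2. For $r\ge3$, $\gamma$ below an absolute constant and $r/\gamma\le d^{c/2}$, the nonadaptive Pauli complexity is $\Theta(dr^2/\gamma^2)$. This holds both for infidelity $\gamma$ and for trace distance $\sqrt\gamma$.
3. The pure-state complexity is $\Theta(d/\gamma)$, with no logarithms. By [8], $\log_25\approx2.322$ is the smallest $a$ for which $O(dr^a)$ copies suffice at fixed accuracy for all ranks.
4. The parameter-counting rate $rd\log d/N$ for squared Frobenius error from $N$ copies is unattainable in the standard experiment. That rate was stated in the original version of [10] and revised in its corrigendum.

The constant $c$ is very small and has not been optimized. I do not determine the exact complexity for larger intermediate ranks, or for $r\ge2$ when $\varepsilon$ is extremely small.

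### Method

Both upper bounds locate the support of $\rho$ by repeated spectral truncation. For Theorem 1 we estimate a matrix $T\succeq\rho$ of small trace, rather than $\rho$ itself. The eigenvectors of $T$ with small eigenvalues can be discarded, which halves the dimension. The main step is Lemma 4, which reduces the trace of $T$ exponentially at almost no cost in variance. Theorem 2 combines the prefix tree of [9] with a new hypercontractive variance bound.

## 2. Preliminaries

We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Frobenius and trace norms. Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices and $U=\{\pm e_1,\pm e_2,\pm e_3\}$. For $u\in U$ put
$$\sigma_u=u\cdot\sigma,\qquad K_u=I+\sigma_u=2|u\rangle\langle u|,\qquad X_u=\tfrac12(I+3\sigma_u).$$
For $u\in U^m$, the symbols $|u\rangle$, $K_u$ and $X_u$ denote tensor products.

Let $\mathbb E_u$ be the uniform average. A uniformly random Pauli measurement of a state $\omega$ returns $u$ with density $\operatorname{tr}(\omega K_u)$ relative to the uniform measure. We write $\mathbb E_\omega$ for expectation under this law. The usual snapshot $X_u$ satisfies $\mathbb E_\omega X_u=\omega$ [5, 11].

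The *leakage* of a projector $\Pi$ is $\ell(\Pi)=\operatorname{tr}\rho(I-\Pi)$. A *$V$-estimator for $\Pi$* is a Hermitian family $Y_u=\Pi Y_u\Pi$ such that, for every state $\omega$,
$$\mathbb E_\omega Y=\Pi\omega\Pi,\qquad \mathbb E_\omega\|Y\|_2^2\le V.$$

Put $\kappa=1+1/\sqrt2<2^{0.772}$.

**Lemma 1.** For every $m$-qubit state $\omega$, every matrix $O$ and every $A\succeq0$,
$$\mathbb E_\omega|\operatorname{tr}OX_u|^2\le\kappa^m\|O\|_2^2,\qquad \mathbb E_\omega\|A^{1/2}X_uA^{1/2}\|_2^2\le\kappa^m(\operatorname{tr}A)^2.$$
In particular, $\Pi X_u\Pi$ is a $\kappa^m(\operatorname{rank}\Pi)^2$-estimator for $\Pi$.

*Proof.* Let $R_u$ be the positive semidefinite operator $O\mapsto\operatorname{tr}(X_uO)X_u$ on the Hilbert space of matrices. For one qubit with Bloch vector $s$, in the normalized Pauli basis,
$$\mathbb E R_u=\frac12\begin{pmatrix}1&s^T\\s&3I\end{pmatrix}\preceq\kappa I.$$
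Given the first $m-1$ outcomes, the last qubit is in some state. Since $R_u$ is a tensor product of positive semidefinite factors, induction gives $\mathbb E_\omega R_u\preceq\kappa^mI$. This is the first claim. For the second, pair this inequality with the positive semidefinite operator $O\mapsto AOA$, whose trace is $(\operatorname{tr}A)^2$. ∎

The first inequality also lowers the exponent in the Pauli shadow-norm bound of [12] from $0.9675$ to $0.772$.

We next record the effect of rank truncation. Let $\omega\succeq0$ have rank at most $r$, let $\hat\omega$ be Hermitian, and let both be supported on $\Pi$. Let $P$ project onto the top $\min(r,\operatorname{rank}\Pi)$ eigenvectors of $\hat\omega$ in the range of $\Pi$. Let $P_*\preceq\Pi$ be a projector of the same rank that contains the support of $\omega$. Since $\operatorname{tr}\hat\omega P\ge\operatorname{tr}\hat\omega P_*$,
$$\operatorname{tr}\omega(\Pi-P)\le\operatorname{tr}(\omega-\hat\omega)(P_*-P)\le\min\{\|\omega-\hat\omega\|_1,\ \sqrt{2r}\,\|\omega-\hat\omega\|_2\}.\tag{1}$$

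**Lemma 2.** Given a projector $P\ne0$ of rank at most $r$ and a $V$-estimator for it, $M$ fresh copies yield a state with
$$\mathbb E(1-F)\le2\ell(P)+2\sqrt{rV/M}.$$

*Proof.* Let $\hat\omega$ be the sample mean and $\eta=\|\hat\omega-P\rho P\|_1$. Then $\mathbb E\eta\le\sqrt{rV/M}$. Let $\hat\rho$ be a state supported on $P$ that is closest to $\hat\omega$ in trace norm. Then $\|\hat\rho-P\rho P\|_1\le\ell(P)+2\eta$. By the Powers–Størmer inequality,
$$2\sqrt F\ge2\operatorname{tr}\sqrt{P\rho P}\sqrt{\hat\rho}\ge2-\ell(P)-\|\hat\rho-P\rho P\|_1.$$
Finally, $1-F\le2(1-\sqrt F)$. ∎

## 3. Halving the dimension

In Sections 3 and 4, all bases are independent and uniform. Only the processing of the data is sequential.

Let $\Pi$ be a projector of rank $D$. A Hermitian family $Y_u=\Pi Y_u\Pi$ is a *$(B,\tau)$-majorant for $\Pi$* if, for every state $\rho$, with $T=\mathbb E_\rho Y$,
$$T\succeq\Pi\rho\Pi,\qquad \operatorname{tr}T\le10\tau D,\qquad \max_u\|Y_u\|\le B,\qquad \mathbb E_\rho\|Y\|_2^2\le BD.$$

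**Lemma 3.** Suppose $D$ is even, $B\ge1$, $1/d\le\tau\le1$ and $\operatorname{rank}\rho\le r$. Given a $(B,\tau)$-majorant, $CB(\tau^{-2}+n)$ copies yield a projector $\Pi'\preceq\Pi$ of rank $D/2$ with
$$\mathbb E\,\ell(\Pi')\le\ell(\Pi)+Cr\tau.$$

*Proof.* Work in the range of $\Pi$. We first find a large subspace on which the variance is small.

Let $S=\mathbb E_\rho Y^2$, and let $\hat S$ be its sample mean over $CBn$ copies. The matrices
$$(S+BI)^{-1/2}(Y^2+BI)(S+BI)^{-1/2}$$
are positive, have mean $I$, and have norm at most $B+1$. By the matrix Chernoff inequality [13], with probability at least $1-d^{-2}$,
$$\tfrac12(S+BI)\preceq\hat S+BI\preceq2(S+BI).$$
Failure contributes at most $d^{-2}\le\tau$ to the expected leakage, so we condition on a successful sample.

Let $P$ project onto the bottom $\lceil3D/4\rceil$ eigenvectors of $\hat S$. Since $\operatorname{tr}(\hat S+BI)\le4BD$, the corresponding eigenvalues of $\hat S+BI$ are at most $16B$. Hence $PSP\preceq32BP$.

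Now work in the range of $P$. Let $\hat T$ be the mean of $PYP$ over $\lceil B/\tau^2\rceil$ fresh copies, and put $Z=\hat T-PTP$. Then $\mathbb EZ^2\preceq32\tau^2I$. Let $Q$ project onto the $D/2$ eigenvectors of $\hat T$ whose eigenvalues are smallest in absolute value. We output $\Pi'=\Pi-Q$.

At least $D/4$ eigenvalues of $\hat T$ have absolute value at least $\lambda=\|Q\hat T\|$. Therefore
$$\lambda\le4\|\hat T\|_1/D\le40\tau+4\|Z\|_2/\sqrt D,\qquad\text{so}\qquad\mathbb E\lambda^2\le C\tau^2.$$
Put $H=PTP+\tau I$. From $QH=Q(\hat T+\tau I)-QZ$ we get
$$HQH\preceq2(\lambda+\tau)^2I+2Z^2,\qquad\text{so}\qquad\mathbb EQ\preceq C\tau^2H^{-2}.$$
Since $0\preceq\mathbb EQ\preceq I$ and the square root is operator monotone,
$$\mathbb EQ\preceq(\mathbb EQ)^{1/2}\preceq C\tau H^{-1}.$$
The matrix $H^{-1/2}P\rho PH^{-1/2}$ has norm at most $1$ and rank at most $r$. Hence $\mathbb E\operatorname{tr}(Q\rho)\le Cr\tau$. ∎

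## 4. Two majorants

Put $\delta=D/d$. Both constructions use the following form of the Cauchy–Schwarz inequality. If the $L_u$ are Hermitian, $f>0$ and $\mathbb E_u[1/f]=1$, then
$$\mathbb E_u[f(u)L_u\rho L_u]\succeq(\mathbb E_uL_u)\,\rho\,(\mathbb E_uL_u).\tag{2}$$

### Large subspaces

The choice $L_u=K_u$ in (2) is easy to estimate, but its trace is too large. We remove the high-weight Pauli terms of $K_u$ with a smooth cutoff.

**Lemma 4.** If $\delta\ge e^{-n/1728}$ and $\delta\tau\ge e^{-n/904}$, then $\Pi$ has a $(CD,\tau)$-majorant.

*Proof.* **Step 1: weights.** Let $\pi(u)=\langle u|\Pi|u\rangle$ and $f(u)=2\delta/(\delta+\pi(u))$. Since $\mathbb E_u\pi=\delta$,
$$\mathbb E_u[1/f]=1,\qquad f\le2,\qquad\|f(u)\Pi K_u\Pi\|_2=d\,f(u)\pi(u)\le2D.\tag{3}$$

**Step 2: a one-qubit identity.** Put $K_u(\zeta)=I+e^\zeta\sigma_u$. Let $\zeta,\zeta'$ be complex numbers with real parts in $[0,1/216]$, and write $a=e^\zeta-1$ and $b=e^{\zeta'}-1$. For $u,v\in U$ let $\chi_{uv}=1-2(u\cdot v)^2\in\{\pm1\}$, and define
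$$\Gamma(u,v)=6\,\mathbf 1_{u=v}K_v+\tfrac32\chi_{uv}\big(aK_{-v}K_u+bK_uK_{-v}+abK_{-v}\big).$$
We claim that for every $2\times2$ matrix $A$,
$$\mathbb E_v\operatorname{tr}(AK_v)\Gamma(u,v)=K_u(\zeta)AK_u(\zeta').\tag{4}$$
The first term of $\Gamma$ contributes $\operatorname{tr}(AK_u)K_u=K_uAK_u$. Checking $A=I,\sigma_1,\sigma_2,\sigma_3$ shows that
$$\tfrac32\,\mathbb E_v\,\chi_{uv}\operatorname{tr}(AK_v)K_{-v}=\sigma_uA\sigma_u.$$
Since $\sigma_uK_u=K_u\sigma_u=K_u$, the other terms contribute $a\sigma_uAK_u+bK_uA\sigma_u+ab\,\sigma_uA\sigma_u$. This proves (4).

**Step 3: the norm grows only at second order.** Let $g$ map $U$ into the unit ball of a Hilbert space. Then
$$\mathbb E_u\,\Gamma(u,v)\otimes g(u)=K_v\otimes g(v)+R.$$
The remainder $R$ is orthogonal to the first term, because $K_vK_{-v}=0$.

We have $\|K_v\|_2=2$ and $\mathbb E_u\|K_{-v}K_u\|_2=\frac23(1+2\sqrt2)$. Also $|a|\le\min(1.005|\zeta|,2.005)$, and likewise for $b$. So the norm of $R$ is at most
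$$3.83(|a|+|b|)+3|ab|\le7(|\zeta|+|\zeta'|).$$
By Pythagoras, the whole expression has norm at most $2e^{13(|\zeta|^2+|\zeta'|^2)}$.

On $n$ qubits, let $K_u(\zeta)=\bigotimes_iK_{u_i}(\zeta)$ and
$$Y_v(\zeta,\zeta')=\mathbb E_u\,f(u)\bigotimes_i\Gamma(u_i,v_i).$$
Applying (4) and the last norm bound one qubit at a time gives
$$\mathbb E_\rho Y_v(\zeta,\zeta')=\mathbb E_u\,f(u)K_u(\zeta)\rho K_u(\zeta'),\qquad \|Y_v(\zeta,\zeta')\|_2\le2d\,e^{13n(|\zeta|^2+|\zeta'|^2)}.\tag{5}$$
Note also that $Y_v(0,0)=f(v)K_v$.

**Step 4: the cutoff.** Let $\xi\sim\mathcal N(0,28n)$ and $\phi(l)=\mathbb P(\xi\ge l-n/4)$. Laplace inversion along $\zeta=x+iy$, with $x=1/216$, gives
$$1-\phi(l)=\int e^{\zeta l}\,d\nu(\zeta),\qquad d\nu=\frac{e^{-\zeta n/4+14n\zeta^2}}{2\pi\zeta}\,dy.$$
This complex measure satisfies
$$\int e^{13n|\zeta|^2}\,d|\nu|\le Ce^{n(-x/4+27x^2)}\int e^{-ny^2}dy\le Ce^{-n/1728}.\tag{6}$$
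Let $\mu$ be the unit point mass at $0$ minus $\nu$. Then
$$L_u:=\int K_u(\zeta)\,d\mu(\zeta)=\sum_{S\subseteq[n]}\phi(|S|)\bigotimes_{i\in S}\sigma_{u_i},$$
with the identity on qubits outside $S$. Averaging over the signs of the $u_i$ gives
$$\mathbb E_uL_u=\phi(0)I\succeq\tfrac12I,\qquad\mathbb E_uL_u^2=\sum_S\phi(|S|)^2\,I.$$
If $\beta\sim\mathrm{Bin}(n,1/2)$ is independent of $\xi$, then $\beta-\xi$ is sub-Gaussian with mean $n/2$ and variance proxy $28.25n$. Hence
$$\sum_S\phi(|S|)^2\le d\,\mathbb P(\beta-\xi\le n/4)\le de^{-n/904}.$$

**Step 5: the majorant.** Let $Y_v$ be the Hermitian part of
$$4\,\Pi\iint Y_v(\zeta,\zeta')\,d\mu(\zeta)\,d\mu(\zeta')\;\Pi.$$
Its mean is $T=4\Pi\,\mathbb E_u[fL_u\rho L_u]\,\Pi$. By (2), $T\succeq\Pi\rho\Pi$. Also $\operatorname{tr}T\le8de^{-n/904}\le8\tau D$.

To bound $Y_v$, use (3) for the atom at $(0,0)$, and use (5) and (6) for the rest. This gives
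$$\|Y_v\|_2\le8D+Cde^{-n/1728}\le CD,$$
which implies both remaining conditions. ∎

### Small subspaces

**Lemma 5.** If $1/D\le\tau\le1$, then $\Pi$ has a $(B,\tau)$-majorant with $B=Cd\,\delta^{0.228}\tau^{-1.772}$.

*Proof.* Let $m$ be the least integer with $2^m\ge1/(\delta\tau)$, so $0\le m\le n$. Write the outcome as $(u,v)\in U^{n-m}\times U^m$. The operator $A_u=\langle u|\Pi|u\rangle$ acts on $m$ qubits and satisfies $0\preceq A_u\preceq I$. Put
$$a_u=\operatorname{tr}A_u,\qquad\bar a=\mathbb E_ua_u=\delta2^m\le2/\tau,\qquad f(u)=\frac{2\bar a}{\bar a+a_u}.$$
Then $\mathbb E_u[1/f]=1$, $f\le2$ and $f(u)a_u\le2\bar a$. Define
$$X'_{uv}=X_v\,\mathbf 1\{\|A_u^{1/2}X_vA_u^{1/2}\|_2\le\kappa^ma_u/\tau\}+\tau I,\qquad Y_{uv}=f(u)\,\Pi(K_u\otimes X'_{uv})\Pi.$$

Let $\omega_u$ be the state of the last $m$ qubits given $u$. By Lemma 1 and Markov's inequality, the indicator vanishes with conditional probability at most $\tau^2\kappa^{-m}$. By Lemma 1 and Cauchy–Schwarz, the resulting bias has Frobenius norm at most $\tau$. Hence
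$$\omega_u\preceq\mathbb E[X'_{uv}\mid u]\preceq\omega_u+2\tau I.$$

The outcome $u$ has density $w(u)=\operatorname{tr}\rho(K_u\otimes I)$, and
$$w(u)K_u\otimes\omega_u=(K_u\otimes I)\rho(K_u\otimes I).$$
So (2) gives $T\succeq\Pi\rho\Pi$. Moreover,
$$\operatorname{tr}T\le2^{n-m}\,\mathbb E_\rho\big[f(u)(1+2\tau a_u)\big]\le10\cdot2^{n-m}\le10\tau D.$$
Finally, $\|Y_{uv}\|_2=2^{n-m}f(u)\|A_u^{1/2}X'_{uv}A_u^{1/2}\|_2$. Therefore $\|Y\|_2\le4D\kappa^m/\tau$ and $\mathbb E\|Y\|_2^2\le16D^2\kappa^m$. The claim follows from $\kappa^m\le2(\delta\tau)^{-0.772}$. ∎

### Iteration

**Proposition 6.** Let $d^{-c}\le\tau\le1$ and $\operatorname{rank}\rho\le r$. Then $Cd(\tau^{-2}+n)$ uniformly random Pauli measurements yield a projector $P\ne0$ of rank at most $r$ with $\mathbb E\,\ell(P)\le Cr\tau$.

*Proof.* Put $D_j=d2^{-j}$ and $\tau_j=\tau2^{-j/20}$, and start from $\Pi_0=I$. As long as $D_j\tau_j\ge1$, apply Lemma 3 with fresh copies and parameter $\tau_j$ to pass from $\Pi_j$ to $\Pi_{j+1}$. The required majorants exist:

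- If $j\le n/1200$, then $\delta\ge e^{-n/1728}$ and $\tau_j\ge e^{-n/2000}$. Lemma 4 applies, with $B_j=Cd2^{-j}$.
- If $j>n/1200$, then $\tau^{-1}\le2^{0.012j}$, so $\tau_j^{-1}\le2^{0.062j}$. Lemma 5 gives $B_j\le Cd2^{-0.11j}$.

The number of copies is
$$C\sum_jB_j(\tau_j^{-2}+n)\le Cd(\tau^{-2}+n)\sum_j2^{-0.01j}.$$
The expected leakage is at most $Cr\sum_j\tau_j\le Cr\tau$.

The process stops at some $j\le n$, with $D_j<1/\tau_j\le d^{0.06}$. Now average $\Pi_jX_u\Pi_j$ over $\lceil d/\tau^2\rceil$ copies. By Lemma 1, the expected trace-norm error is at most $(\kappa^nD_j^3\tau^2/d)^{1/2}\le\tau$. Apply (1) to obtain $P$. ∎

Take $\tau=\gamma/r$. Then apply Lemma 2 with $V=\kappa^nr^2$ and $M=\lceil dr^2/\gamma^2\rceil$, noting that $r\kappa^n\le d$. This proves the assertion of Theorem 1 about uniform bases.

## 5. The prefix tree

We use the tree of [9], with subspaces in place of vectors. A measurement at *level $m$* measures the first $n-m$ qubits in the $\sigma_3$ basis and the last $m$ in uniformly random Pauli bases.

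For $x\in\{0,1\}^{n-m}$ let $\rho_x=\langle x|\rho|x\rangle$ and $p_x=\operatorname{tr}\rho_x$. Each $\rho_x$ has rank at most $r$, and its diagonal blocks are $\rho_{x0}$ and $\rho_{x1}$. We construct projectors $P_x$ of rank at most $r$ and track
$$L_m=\mathbb E\sum_{x\in\{0,1\}^{n-m}}\operatorname{tr}\rho_x(I-P_x).$$

**Lemma 7.** Suppose every $m$-qubit projector of rank at most $2r$ has a $V_m$-estimator. Use $N_m$ copies at level $m$, and put $b_m=2^{n-m}V_m/N_m$. Then one can achieve
$$L_m\le L_{m-1}+\sqrt{2rb_m}.$$
If $r=1$, then also $\sqrt{L_m}\le\sqrt{L_{m-1}}+\sqrt{2b_m}$.

*Proof.* Condition on the earlier levels and put $\Pi_x=P_{x0}\oplus P_{x1}$. Sum the estimator for $\Pi_x$ over the copies with prefix $x$, and divide by $N_m$. This estimates $\Pi_x\rho_x\Pi_x$ with an error $E_x$ satisfying $\mathbb E\|E_x\|_2^2\le p_x\beta$, where $\beta=V_m/N_m$. Define $P_x$ as in (1). The first claim follows from $\sum_x\sqrt{p_x}\le2^{(n-m)/2}$.

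Now let $r=1$. Put $l_x=\operatorname{tr}\rho_x(I-\Pi_x)$ and $p'=p_x-l_x$. The added leakage at $x$ is $\Delta=p'\sin^2\vartheta$, where $\|P_*-P_x\|_2=\sqrt2\sin\vartheta$. The first inequality in (1) gives $p'\Delta\le2\|E_x\|_2^2$.

Thus $e=\mathbb E\Delta$ satisfies $p'e\le2\beta(p'+l_x)$ and $e\le p'$. It follows that $e^2\le2\beta(e+l_x)$, so $e\le2\beta+\sqrt{2\beta l_x}$. Summing over $x$ and using Cauchy–Schwarz gives
$$L_m\le L_{m-1}+2b_m+\sqrt{2b_mL_{m-1}},$$
which implies the second claim. ∎

**Proof of Theorem 2 for $r=1$.** Start from $L_0=0$. Take $V_m=4\kappa^m$ and $N_m=\lceil N(\kappa/2)^{m/4}\rceil$. The total number of copies is $O(N+n)$, and
$$\sqrt{L_n}\le\sum_m\sqrt{2b_m}\le C\sqrt{d/N}.$$
The final projector is a pure state with expected infidelity $L_n$. Take $N=\lceil Cd/\gamma\rceil$. ∎

**End of the proof of Theorem 1.** Let $N=\lceil dr^2/\gamma^2\rceil$. Let $m_0$ be the least positive integer with $2^{cm_0}\ge r/\gamma$. Then $m_0\le n$ and $m_0\le Cr/\gamma$.

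By Proposition 6, any number $M\ge0$ of copies of an $m_0$-qubit state of rank at most $r$ gives expected leakage at most
$$C\Big(\gamma+r\sqrt{\frac{2^{m_0}}{M+1}}+\frac{m_02^{m_0}}{M+1}\Big).$$
The last term makes the bound trivial when $M$ is too small for the proposition.

Measure $N$ copies at level $m_0$, and apply this bound separately to each prefix $x$. The count $M_x$ of that prefix is binomial, so $\mathbb E[1/(M_x+1)]\le1/(Np_x)$. Weighting by $p_x$ gives
$$L_{m_0}\le C\big(\gamma+r\sqrt{d/N}+m_0d/N\big)\le C\gamma.$$

For $m>m_0$ take $V_m=4\kappa^mr^2$ and $N_m=\lceil N(\kappa/2)^{m/4}\rceil$. Since $r\le2^{cm}\le(2/\kappa)^{m/2}$, we have $\sqrt{2rb_m}\le C\gamma(\kappa/2)^{m/8}$. Hence $L_n\le C\gamma$, using $O(N)$ copies in total. Apply Lemma 2 as before. ∎

## 6. Every rank

Fix $p=1.51$. For an $m$-qubit matrix, write $|A|_p=(2^{-m}\operatorname{tr}|A|^p)^{1/p}$ for the normalized Schatten norm. Let $p'$ be the conjugate exponent.

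**Lemma 8.** For each $m$-qubit state $\omega$ there is a Hermitian family $(X^\omega_u)_{u\in U^m}$ such that $\mathbb E_{\omega'}X^\omega=\omega'$ for every state $\omega'$, and
$$\mathbb E_\omega\operatorname{tr}(AX^\omega BX^\omega)\le5^m|A|_p|B|_p\qquad\text{for all }A,B\succeq0.$$

**Proof of Theorem 2, given Lemma 8.** Fix a projector $\Pi$ of rank at most $2r$, with $2^m\ge r$. The quantity $\mathbb E_\omega\|Y\|_2^2$ is convex in the unbiased family $Y$, and linear in $\omega$ on a compact convex set. By the minimax theorem and Lemma 8, there is a single estimator for $\Pi$, independent of $\omega$, with
$$V_m=C\,5^m(r2^{-m})^{2/p}\le C\,2^mr^{\log_2(5/2)}(r2^{-m})^{1/400}.$$
Here we used $2/p-\log_2(5/2)>1/400$. The estimator can be found by a convex program of size polynomial in $2^m$.

Start the tree at level $\lfloor\log_2r\rfloor$ with $P_x=I$. At higher levels take $N_m=\lceil N(r2^{-m})^{1/800}\rceil$. This uses $O(N+n)$ copies, and Lemma 7 gives
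$$L_n\le C\sqrt{dr^{\log_25}/N}.$$
Since $rV_n\le Cdr^{\log_25}$, Lemma 2 with $M=N$ gives the same bound on the expected infidelity. ∎

The proof of Lemma 8 uses state-dependent dual frames, as in [14]. Its induction follows the pattern of proofs of qubit hypercontractivity [15]. We need three matrix inequalities.

**(A)** (Ball, Carlen and Lieb [16].) If $|G+H|_p=|G-H|_p$, then
$$|G|_p^2+(p-1)|H|_p^2\le|G+H|_p^2.$$

**(B)** (King [17].) If $W_k,R_k\succeq0$ and $|R_k|_{p'}\le1$, then
$$\Big|\sum_kW_k\otimes R_k\Big|_{p'}\le\Big|\sum_kW_k\Big|_{p'}.$$
This is the Lieb–Thirring inequality $\operatorname{tr}(GHG^*)^{p'}\le\operatorname{tr}\big((G^*G)^{p'}H^{p'}\big)$, with $G=(W_1^{1/2},W_2^{1/2},\dots)\otimes I$ and $H=\bigoplus_kI\otimes R_k$.

**(C)** Let $A_i,B_i,X$ be Hermitian and $S,R\succeq0$. If $\sum A_i^2\preceq S^2$ and $\sum B_i^2\preceq R^2$, then
$$\Big|\sum_i\operatorname{tr}(A_iXB_iX)\Big|\le\operatorname{tr}(SXRX).$$
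To prove (C), assume by continuity that $S,R\succ0$. Write $\mathcal L,\mathcal R$ for left and right multiplication, and put $\mathcal T=\sum_i\mathcal L_{A_i}\mathcal R_{B_i}$. The operator $\mathcal L_S^{-1}\mathcal T\mathcal R_R^{-1}$ is a row contraction times a column contraction, so its norm is at most $1$. It is similar to the self-adjoint operator $(\mathcal L_S\mathcal R_R)^{-1/2}\mathcal T(\mathcal L_S\mathcal R_R)^{-1/2}$. Hence $\pm\mathcal T\preceq\mathcal L_S\mathcal R_R$, which is (C).

**Proof of Lemma 8.** We use induction on $m$. The case $m=0$ is trivial.

**Step 1: construction.** Let $X'$ be the family for the marginal of $\omega$ on the first $m-1$ qubits. Given their outcome $u'$, let $s$ be the Bloch vector of the last qubit under $\omega$. Take $s=0$ if $u'$ has probability zero. For the last outcome $u$, put
$$y=s+3u(1-s\cdot u),\qquad X^\omega=X'\otimes\tfrac12(I+y\cdot\sigma).$$
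Under any Bloch vector $s'$ we have $\mathbb Eu=s'/3$ and $\mathbb Euu^T=I/3$. So $\mathbb Ey=s'$, and $X^\omega$ is unbiased for every state. Under $s$ itself,
$$\mathbb Eyy^T=ss^T+3\operatorname{diag}(1-s_i^2).$$

Normalize $|A|_p=|B|_p=1$. Write $A=\sum_{\mu=0}^3A_\mu\otimes\sigma_\mu$ with $\sigma_0=I$, and likewise for $B$. Put $a=|A_0|_p\le1$ and $b=|B_0|_p\le1$. Define
$$\varphi(G,H)=5^{1-m}\operatorname{tr}(GX'HX'),\qquad\varphi_{\mu\nu}=\varphi(A_\mu,B_\nu).$$
Write $\varphi_{i0}=t_i\varphi_{00}$ and $\varphi_{0i}=t'_i\varphi_{00}$. Positivity of $A$ and $B$ allows us to take $|t|,|t'|\le1$.

For $x=\frac12(I+y\cdot\sigma)$ we have
$$\operatorname{tr}x^2=\tfrac12(1+|y|^2),\qquad\operatorname{tr}\sigma_ix^2=y_i,\qquad\operatorname{tr}\sigma_ix\sigma_jx=\tfrac12(1-|y|^2)\delta_{ij}+y_iy_j.$$
Therefore $\Psi:=5^{1-m}\mathbb E[\operatorname{tr}(AX^\omega BX^\omega)\mid u']$ equals
$$\varphi_{00}\big(5-|s|^2+s\cdot(t+t')\big)-\sum_{i,j=1}^3J^0_{ij}\varphi_{ij},\qquad J^0=(1-|s|^2)I+3\operatorname{diag}(s_i^2)-ss^T.$$
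We must show that $\mathbb E\Psi\le5$.

**Step 2: eliminating $s$.** Put
$$\epsilon_i=\operatorname{sgn}s_i,\qquad\eta_i=(2|s_i|-1)_+,\qquad h_i=s_i-\epsilon_i\eta_i.$$
Then $h_i^2=s_i^2-\eta_i=\min(|s_i|,1-|s_i|)^2$. Add to $\Psi$ the nonnegative quantity $\sum_i\eta_i\varphi(A_0-\epsilon_iA_i,B_0-\epsilon_iB_i)$. With $J=J^0-\operatorname{diag}(\eta_i)$, this gives
$$\Psi\le\varphi_{00}\big(5-|h|^2+h\cdot(t+t')\big)-\sum_{i,j}J_{ij}\varphi_{ij}.$$

The diagonal of $J$ is nonnegative, and
$$z^TJz=\sum_i(1+h_i^2)z_i^2-\sum_{i<j}(s_jz_i+s_iz_j)^2.$$
So $0\le\lambda_{\max}(J)\le5/4$. Direct expansion also gives
$$\big\|J-(\tfrac43-|s|^2)I\big\|_2^2=|s|^4-\tfrac23|s|^2+\tfrac13+\sum_ih_i^2\big(h_i^2+2s_i^2-\tfrac23\big).$$
A summand is at most $1/48$ if $|s_i|\le1/2$. Otherwise it equals $3(1-|s_i|)^2(|s_i|-\frac13)^2\le1/27$. So the right side is at most $7/9$, and any two eigenvalues of $J$ differ by at most $\sqrt{14/9}<5/4$.

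With $\theta=\lambda_{\max}(J)-5/8$, we therefore have $|\theta|\le5/8$ and $\|J-\theta I\|\le5/8$. Put $S_A=(\sum_{i=1}^3A_i^2)^{1/2}$, and define $S_B$ likewise. For a real contraction $O$, the matrices $\sum_jO_{ij}B_j$ have sum of squares at most $S_B^2$. So (C), together with completing the square in $h$, gives
$$\Psi\le\varphi_{00}\Big(5+\frac{|t|^2+|t'|^2}2\Big)+\frac58\Big|\sum_{i=1}^3\varphi_{ii}\Big|+\frac58\varphi(S_A,S_B).\tag{7}$$

**Step 3: the first term of (7).** By induction, $\mathbb E\varphi_{00}\le ab$. Let $W=5^{1-m}X'B_0X'\succeq0$. By induction and duality, $2^{m-1}|\mathbb EW|_{p'}\le b$.

For each $u'$ choose a $2\times2$ matrix $R\succeq0$ with $|R|_{p'}=1$ and $\frac12\operatorname{tr}R(I+t\cdot\sigma)=|I+t\cdot\sigma|_p$. By Hölder's inequality and (B),
$$\mathbb E\,\varphi_{00}|I+t\cdot\sigma|_p=\tfrac12\operatorname{tr}\big(A\,\mathbb E[W\otimes R]\big)\le2^{m-1}|\mathbb EW|_{p'}\le b.$$
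The binomial series gives
$$|I+t\cdot\sigma|_{3/2}^{3/2}\ge1+\tfrac38|t|^2+\tfrac3{128}|t|^4\ge(1+|t|^2/4)^{3/2}.$$
Since $p\ge3/2$, we obtain $\mathbb E\varphi_{00}(1+|t|^2/4)\le b$. Symmetrically, $\mathbb E\varphi_{00}(1+|t'|^2/4)\le a$. So the first term of (7) has mean at most $ab+2a+2b$.

**Step 4: the other terms.** Let $A_+=A_1+iA_2$ and $\alpha^2=|A_3|_p^2+|A_+|_p^2$. Define $B_+$ and $\beta$ likewise. Note that $|A_1\otimes\sigma_1+A_2\otimes\sigma_2|_p=|A_+|_p$. Apply (A) twice, using conjugation by $\sigma_3$ and then by $\sigma_1$ on the last qubit. This gives
$$0.51\,\alpha^2\le1-a^2,\qquad0.51\,\beta^2\le1-b^2,\qquad\text{hence}\qquad\alpha\beta\le\frac{1-ab}{0.51}.$$

For arbitrary $G,H$, polar decomposition and Cauchy–Schwarz give
$$|\varphi(G,H)|^2\le\varphi(|G|,|H^*|)\,\varphi(|G^*|,|H|).$$
By induction, $\mathbb E|\varphi(G,H)|\le|G|_p|H|_p$. Since $\sum_i\varphi_{ii}=\varphi(A_3,B_3)+\operatorname{Re}\varphi(A_+,B_+^*)$, we get $\mathbb E|\sum_i\varphi_{ii}|\le\alpha\beta$.

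Next, $S_A^2=A_3^2+\frac12A_+^*A_++\frac12A_+A_+^*$. The map $G\mapsto\operatorname{tr}G^{p/2}$ is subadditive on positive matrices. With Hölder's inequality for three terms, this gives
$$|S_A|_p^2\le3^{2/p-1}\alpha^2\le3^{1/3}\alpha^2.$$
Thus $\mathbb E\varphi(S_A,S_B)\le3^{1/3}\alpha\beta$.

Finally, $\frac58(1+3^{1/3})<1.527<3\cdot0.51$. So (7) yields
$$\mathbb E\Psi\le ab+2a+2b+3(1-ab)=5-2(1-a)(1-b)\le5.\qquad∎$$

## 7. Proof of Theorem 3

We perturb the support and bound the trace of the Fisher information, as in [10, 4]. The new feature is a second low-rank component, whose noise hides the first-order effect of the perturbation.

**The prior.** Put $k=\lfloor r/3\rfloor$, $b=\lceil\log_2k\rceil$, $h=k(d-k)$ and $\theta=2000\varepsilon\le1/3$. The hypotheses force $d/r$ to be large. Let $\Gamma$ be a $(d-k)\times k$ matrix of independent real standard Gaussians, and put $G=\Gamma/\sqrt h$. Define
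$$A=W\begin{pmatrix}I_k/\sqrt k\\\theta G\end{pmatrix},\qquad\rho=\frac12\rho_0+\frac12\frac{AA^*}{\|A\|_2^2}.$$
Here $W=\bigotimes_iW_i$ is a product unitary and $\rho_0$ is a normalized projector of rank $2k$. So $\rho$ has rank at most $r$. We choose $W$ and $\rho_0$ as follows.

- *Nonadaptive case.* Take $\rho_0$ and the $W_i$ independent and Haar distributed. For a fixed unit vector $\psi$, the variable $2k\langle\psi|\rho_0|\psi\rangle$ has law $\mathrm{Beta}(2k,d-2k)$. Hence $\mathbb E\langle\psi|\rho_0|\psi\rangle^{-1}\le2d$.
- *Adaptive Pauli case.* Let $W_i|0\rangle$ have Bloch vector $(1,1,1)/\sqrt3$. Fix $\rho_0$ such that $\langle u|\rho_0|u\rangle\ge1/(2d)$ for all $u\in U^n$. A Haar-random choice violates each of these $6^n$ conditions with probability $e^{-\Omega(k)}$, so such a $\rho_0$ exists when $r\ge Cn$.

**Information from one copy.** Condition on the earlier outcomes. After refinement, the measurement has elements $w_o\psi_o\psi_o^*$, where the $\psi_o$ are unit product vectors and $\sum_ow_o=d$. For continuous outcomes, replace sums by integrals. Put
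$$z_o=\langle\psi_o|\rho_0|\psi_o\rangle,\qquad q_o=\|A^*\psi_o\|^2/\|A\|_2^2.$$
Outcome $o$ has probability $w_o(z_o+q_o)/2$. Since $\|A\|_2\ge1$, differentiation gives $\|\nabla_\Gamma q_o\|_2\le4\theta\sqrt{q_o/h}$. So the trace of the Fisher information is at most
$$\frac{8\theta^2}h\sum_ow_o\frac{q_o}{z_o+q_o}.\tag{8}$$

Write $A=A_0+\theta A_1$ according to its two blocks. Then $q_o\le2\|A_0^*\psi_o\|^2+2\theta^2\|A_1^*\psi_o\|^2$, and hence
$$\frac{q_o}{z_o+q_o}\le\frac{\sqrt2\,\|A_0^*\psi_o\|}{\sqrt{z_o}}+\frac{2\theta^2\|A_1^*\psi_o\|^2}{z_o}.$$
Since $\sum_ow_o\|A_1^*\psi_o\|^2=\|G\|_2^2$, the second term contributes at most $4\theta^2d$ to the expected sum in (8).

For the first term, the first $k$ standard basis vectors all begin with $n-b$ zeros. Therefore
$$\|A_0^*\psi_o\|\le k^{-1/2}\prod_{i\le n-b}|\langle\psi_{o,i}|W_i|0\rangle|.$$
In the nonadaptive case the factors are independent, each with mean $2/3$. In the Pauli case, the uniform average of a factor over the two outcomes is $\frac12(1+2/\sqrt6)^{1/2}<0.675$, whichever basis is chosen. In both cases the first term contributes at most
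$$Cd\sqrt{d/k}\;0.675^{\,n-b}\le Cd\,2^{-(n-b)/15}\le Cd\,(r/d)^{1/15}\le Cd\varepsilon^2.$$
So (8) has expectation at most $C\varepsilon^4d/h$.

The scores of successive copies are martingale differences, so these bounds add. Apply the Gaussian logarithmic Sobolev inequality to the posterior of $\Gamma$, as in [18]. For $N$ copies, the mutual information satisfies
$$\mathcal I:=I(\Gamma;\text{data},W,\rho_0)\le\tfrac12\mathbb E\|\nabla_\Gamma\log\text{likelihood}\|_2^2\le CN\varepsilon^4d/h.\tag{9}$$

**Information needed.** Let $\mathcal S$ be the event that $\frac12\|\hat\rho-\rho\|_1\le\varepsilon$ and $\|G\|\le3/\sqrt k$. By the standard bound on the norm of a Gaussian matrix,
$$\mathbb P(\mathcal S)\ge2/3-e^{-(d-k)/2}\ge1/2.$$

Fix $\hat\rho$, $W$ and $\rho_0$, and suppose that $G$ and $G'$ both satisfy $\mathcal S$. Put $Z=1+\theta^2\|G\|_2^2\le2$, and define $Z'$ likewise. The top-left and bottom-left blocks of $W^*(\rho-\rho')W$ give
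$$\Big|\frac1Z-\frac1{Z'}\Big|\le8\varepsilon,\qquad\frac\theta{\sqrt k}\Big\|\frac GZ-\frac{G'}{Z'}\Big\|_1\le8\varepsilon.$$
Since $\theta\|G'\|_1/\sqrt k\le1$, it follows that $\|G-G'\|_1\le32\varepsilon\sqrt k/\theta$. Hence
$$\|G-G'\|_2^2\le\|G-G'\|\,\|G-G'\|_1\le192\varepsilon/\theta<0.1.$$

So $\mathcal S$ confines $\Gamma$ to a ball of radius $\sqrt{0.1h}$. Such a ball has Gaussian measure at most $(0.1e^{0.9})^{h/2}\le2^{-h}$. Thus $\mathcal S$ has probability at least $1/2$ under the joint law, and at most $2^{-h}$ when $\Gamma$ is drawn independently of everything else.

The data-processing inequality now gives $\mathcal I\ge(h/2-1)\log2$. Comparing with (9),
$$N=\Omega\big(h^2/(d\varepsilon^4)\big)=\Omega(dr^2/\varepsilon^4).\qquad∎$$
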